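\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title{\textbf{Six Is the Critical Dimension for\\ Zeroth-Order Nonconvex Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimensions in which the exponent in the $\eps^{-2}$ rate of gradient descent is optimal. Let $f:\R^d\to\R$ have an $H$-Lipschitz gradient and initial gap at most $\Delta$, and put $M=H\Delta/\eps^2$. For $d\ge6$, every randomized algorithm needs
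\[
 \Omega\bigl(M/\log^{10}M\bigr)
\]
queries to find a point with gradient norm at most $\eps$, even if it receives exact gradients. For $d\le5$, a randomized algorithm finds such a point with $O(M^{1-c})$ function values, where $c>0$ is absolute. Queries are unrestricted and the gap is global. The lower bound hides a descending path in nested basins, which the path leaves at random times. The algorithm exploits the fact that, below dimension six, basins large enough to hide a path can be located by repeated sampling. Our constant $c$ is very small, and we do not determine the exact exponents in dimensions four and five.
\end{abstract}

\section{Introduction}

We consider a nonconvex objective $f:\R^d\to\R$ with $H$-Lipschitz gradient and $f(0)-\inf f\le\Delta$. An algorithm evaluates $f$ at points of its choice and must return
\[
 x_{\rm out}\in\R^d\quad\text{with}\quad\norm{\nabla f(x_{\rm out})}\le\eps .
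\]
Gradient descent does this in $O(M)$ steps, where $M=H\Delta/\eps^2$. With finite differences, each step costs $d+1$ function values.

Lower bounds explain the factor $M$ by a chain of $M$ hidden stages, and they use the dimension to hide them. Zhang et al.~\cite{Zhang} prove a joint dimension and accuracy bound for stochastic function values using a chain in logarithmic dimension. Their queries are confined to a ball and their objective is unbounded below. Xia and Yuan~\cite{XY} allow unrestricted queries and a global gap, in dimension at least of order $M\log M$. In contrast, $O(\log M)$ queries suffice in dimension one~\cite{CBS} and $O(\sqrt M)$ suffice in dimension two~\cite{HZ}. Citing this contrast, Xia and Yuan ask whether linear dependence on the gap becomes optimal above some dimension. The study of such dimension effects goes back to Vavasis~\cite{Vav}.

\paragraph{The critical dimension.}
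For smooth objectives and exact oracles, we show that this threshold exists and equals six. Theorem~\ref{thm:lower} gives a nearly linear lower bound in dimension six. Theorem~\ref{thm:upper} gives a polynomial improvement over gradient descent in dimension five. All other dimensions follow by adding unused variables. The threshold is the same whether or not the oracle returns gradients. Table~\ref{tab:comparison} lists the rates.

\begin{table}[t]
\centering\small
\caption{Exact-oracle complexity on $\R^d$ for $H=\Delta=1$. Lower bounds cover randomized algorithms unless noted.}
\label{tab:comparison}\medskip
\begin{tabular}{@{}llll@{}}
\toprule
Work & Dimension & Upper bound & Lower bound\\
\midrule
Gradient descent & any & $O(d\eps^{-2})$ values & ---\\
Chewi et al.~\cite{CBS} & $1$ & $O(\log(1/\eps))$ & ---\\
Hollender--Zampetakis~\cite{HZ} & $2$ & $O(\eps^{-1})$ values & $\Omega(\eps^{-1})$, deterministic\\
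Carmon et al.~\cite{CDHS} & $\mathrm{poly}(1/\eps)$ & --- & $\Omega(\eps^{-2})$\\
Xia--Yuan~\cite{XY} & $\gtrsim\eps^{-2}\log(1/\eps)$ & --- & $\Omega(d\eps^{-2})$ values\\
\midrule
\textbf{Theorem~\ref{thm:lower}} & $d\ge6$ & --- & $\Omega(\eps^{-2}/\log^{10}(1/\eps))$\\
\textbf{Theorem~\ref{thm:upper}} & $d\le5$ & $O(\eps^{-2+2c})$ values & ---\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Where the number six comes from.}
The following count motivates both proofs. Take $H=\eps=1$, and suppose that lowering $f$ by $T$ costs about $T$ queries. The relevant sublevel set should meet $T$ cells of side $\sqrt T$, since otherwise it could be explored on a grid. It therefore has volume $T^{d/2+1}$. To resist sampling, it should lie in a basin that is $T$ times larger. The basin should itself fill at most a $1/T$ fraction of a ball of radius $T$. Together these requirements read
\[
 T^{d/2+3}\le T^d,\qquad\text{that is,}\qquad d\ge6 .
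\]

\section{Related Work}

\subsection{Stationary points in low dimension}

Vavasis~\cite{Vav} combined grid search with descent on the unit cube and proved a deterministic lower bound in the plane. Bubeck and Mikulincer~\cite{BM} introduced methods that trap a gradient flow, and proved a randomized planar lower bound. Hollender and Zampetakis~\cite{HZ} treated the unconstrained problem. There the search region has radius of order $\Delta/\eps$, so savings on the unit cube do not transfer. Zhou, Sugiyama, and Suzuki~\cite{ZSS} study trapping under higher-order smoothness.

Our algorithm borrows the distance penalty of the trapping methods and Aldous's idea~\cite{Aldous} of sampling before a local search. Its multistage sampler is a form of the splitting method, as in~\cite{AV}.

\subsection{Lower-bound context}

The bound of Carmon et al.~\cite{CDHS} uses a new direction for each stage. Random paths with a clock coordinate appear in lower bounds for discrete local search~\cite{SZhang}. We follow Zhang et al.~\cite{Zhang} in placing smooth cutoffs along a clock and in comparing the real transcript with a shadow transcript from which future regions are removed. Xia and Yuan~\cite{XY} use recursive constructions to enlarge the range of the gap in high dimension. Their function class also has a prescribed Lipschitz constant, which we do not impose.

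\section{Model and Complexity Measures}

An instance is a differentiable $f:\R^d\to\R$ with $H$-Lipschitz gradient and $f(0)-\inf f\le\Delta$. Norms are Euclidean. A randomized adaptive algorithm succeeds if, on every instance, its output has gradient norm at most $\eps$ with probability at least $1/2$.

Let $N_d^0$ be the least query budget of a successful algorithm that observes $f(x)$. Define $N_d^1\le N_d^0$ in the same way for the oracle $(f(x),\nabla f(x))$. Replacing $f$ by $(H/\eps^2)f(\eps\,\cdot/H)$ shows that both depend on $H,\Delta,\eps$ only through $M$. Both are nondecreasing in $d$, because an objective may ignore variables. The letters $c,C$ denote positive absolute constants whose values may change.

\section{Main Results}

\begin{theorem}[Lower bound from dimension six]\label{thm:lower}
For all $d\ge6$ and $M\ge C$,
\[
 N_d^1(M)\ge cM/\log^{10}M .
\]
The hard objectives are $C^\infty$.
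\end{theorem}

\begin{theorem}[Upper bound through dimension five]\label{thm:upper}
For all $d\le5$ and $M\ge1$,
\[
 N_d^0(M)\le CM^{1-c}.
\]
\end{theorem}

Gradient descent gives $N_d^0(M)=O(dM)$, so the two theorems determine the threshold.

\begin{corollary}[Critical dimension]
For fixed $d$ and either oracle, $N_d^i(M)=M^{1-o(1)}$ as $M\to\infty$ if and only if $d\ge6$.
\end{corollary}

\section{Lower-Bound Construction}

\subsection{Proof overview}

Write $x=(s,w)\in\R\times\R^5$ and $w=(z,y)\in\R^4\times\R$. We call $s$ the clock. The objective decreases with $s$ inside a moving ball, the \emph{head}, and increases with $s$ elsewhere. A deep head must be wide to be smooth. To keep it narrow, we surround it by nested basins, called \emph{shells}, which absorb most of the depth.

A shell lasts for clock time about $T$, and its cross-section has volume about $T^4$. Its position is uncertain on a set of volume $T^5$, so a query meets it with probability about $1/T$. The head needs radius $T^{2/3}$ to leave the shell. To hide this exit equally well, we first flatten the shell and then let the head leave at a random place and time.

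\subsection{The nested shells}

Fix a smooth $\sigma:\R\to[0,1]$ that is zero on $(-\infty,0]$, one on $[1,\infty)$, convex near zero, and has $\sigma'>0$ on $(0,1)$. Put $\Sigma(t)=\int_{-\infty}^t\sigma$ and $\chi(w)=1-\sigma(2\norm w-1)$. Then
\begin{equation}\label{eq:cutoff}
 1-\chi\le C\norm{\nabla\chi}\qquad\text{wherever }\chi\ge1/3 .
\end{equation}
A quantity \emph{glides} from $A$ to $B$ on $[s_1,s_2]$ if it equals $A+(B-A)\sigma((s-s_1)/(s_2-s_1))$ there. We choose a large constant $K$, then a large constant $T_0$, and take $L\ge T_0$.

\paragraph{The tree.}
Nodes are clock intervals, and the root is $[0,L]$. A node of length $T<T_0$ is a leaf. Any other node is cut into nine equal phases, and its third phase is cut into $\lceil T^{1/4}\rceil$ equal children. Their length is $T_-\asymp T^{3/4}$. The depth is at most $1+\log\log L/\log(4/3)$, and $\log9/\log(4/3)<8$. Hence there are at least $cL/\log^8L$ leaves, each of length at least one.

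A node $\nu$ of length $T$ has independent uniform variables
\[
 \xi_\nu\in[-T,T]^5,\qquad \zeta_\nu\in[-T^{5/6}/10,T^{5/6}/10]^4,\qquad \tau_\nu\in[0,T/2].
\]
It also has a start point $a_\nu$ and an end point $a'_\nu$ in $\R^5$. For the root these are $0$ and $\xi_\nu$. The first child $\nu_1$ starts at $a_\nu$, each later child starts where the previous one ends, and
\[
 a'_{\nu_i}=a_\nu+\operatorname{fold}(\xi_{\nu_1}+\dots+\xi_{\nu_i}).
\]
Here $\operatorname{fold}$ maps each coordinate into $[-T^{4/5}/10,T^{4/5}/10]$ by repeated reflection.

\paragraph{The motion.}
The head is the closed ball with center $\gamma(s)$ and radius $r(s)$. It enters a node of length $T$ at $a=a_\nu$ and leaves at $a'_\nu$, both times with radius $T^{2/3}$. In a leaf, its center glides between these points. An internal node has a shell, the support of
\[
 \psi_\nu(s,w)=\alpha(s)\,\chi\Bigl(\frac{z-a_z}{p_z(s)},\frac{y-a_y}{p_y(s)}\Bigr).
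\]
The set where $\psi_\nu=1$ is its \emph{floor}. The phases are as follows. Quantities not mentioned stay constant.
\begin{enumerate}
\item The radius glides to $4T^{4/5}$.
\item The shell is switched on with $\alpha=1$ and $p_z=p_y=T^{4/5}$. The radius glides to $T_-^{2/3}$.
\item The children are run in order.
\item The $y$-coordinate of $\gamma$ glides to $a_y$.
\item The logarithms of $p_z,p_y$ glide to those of $T^{5/6}$ and $KT^{2/3}\log T$, respectively.
\item The center glides to $a+(\zeta_\nu,0)$.
\item A parameter $\theta$ glides from $0$ to $T$. With $\lambda=(\theta-\tau_\nu)/T^{2/3}$, set
\[
 r=T_-^{2/3}+(T^{2/3}-T_-^{2/3})\sigma(\lambda),\qquad
 \gamma=a+\bigl(\zeta_\nu,T^{2/3}\Sigma(\lambda-1)\bigr).
\]
\item The weight $\alpha$ glides to zero.
\item The center glides to $a'_\nu$.
\end{enumerate}
For $s\le-L$ the head has center $0$ and radius $10L$. On $[-L,0]$ its radius glides to $L^{2/3}$. For $s\ge L$ it is fixed. We call phase~2 and the interval $[-L,0]$ \emph{narrowing}, and the part of phase~7 with $\lambda\ge1$ \emph{climbing}.

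For large $T_0$, the definitions give the following facts.
\begin{itemize}
\item During a node, the head and the node's shell stay within $4T$ of $a$. Since $T_-\ll T^{4/5}$, everything belonging to a child lies on its parent's floor.
\item From phase~3 until it starts climbing, the head lies on the node's floor. In phase~8 it is disjoint from the shell.
\item At all times, $\norm{\gamma'},|r'|\le C$ and $\norm{\gamma''},|r''|\le C/r$.
\item Every cross-section of the shell has volume at most $CT^4\log T$.
\end{itemize}

\paragraph{The objective.}
Let $u_*(s)$ be smooth and nondecreasing, equal to $6L+2s$ on $[-L,L+1]$, constant on each side of $[-L-1,L+2]$, and with $|u_*''|\le C$. For an internal node starting at clock $s_\nu$, put $u_\nu(s)=T+2(s-s_\nu)$.

Define the height $u(s,w)$ by starting from $u_*$ and processing the shells present at clock $s$ from the outside in. The shell of $\nu$ replaces $u$ by $u^{1-\psi_\nu}u_\nu^{\psi_\nu}$. Finally, set
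\begin{equation}\label{eq:hard}
 \varphi(s,w)=\chi\Bigl(\frac{w-\gamma(s)}{r(s)}\Bigr),\qquad
 f=-s+(1-\varphi)u+2\Sigma(s-L)+\Sigma(\norm w-4L).
\end{equation}

\subsection{Admissibility and the stationary set}

\begin{lemma}\label{lem:admissible}
Every realization of $f$ is $C^\infty$ and satisfies $\norm{\nabla^2f}\le C$ and $f(0)-\inf f\le L+1$. Moreover, $\norm{\nabla f(s,w)}\ge c$ unless $s\ge L$ and $w$ lies in the head.
\end{lemma}

\begin{proof}
Glides are flat at their endpoints, and each shell is switched on in the interior of $\{\varphi=1\}$. Thus $f$ is smooth. Also $f(0)=0$ and $f\ge-s+2\Sigma(s-L)\ge-L-1$.

\emph{Curvature.} At a point whose innermost shell is that of $\nu$,
\begin{equation}\label{eq:height}
 u=u_+^{1-\psi_\nu}u_\nu^{\psi_\nu},\qquad T\le u_\nu\le u_+\le CT^{4/3},
\end{equation}
where $u_+(s)$ is the parent's height, or $u_*$ for the root. The semiaxes are at least $KT^{2/3}\log T$. Hence $\norm{\nabla^i\log u}\le CT^{-2i/3}$ for $i=1,2$, and
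\begin{equation}\label{eq:wall}
 \norm{\nabla_wu}\le C'u/(KT^{2/3})
\end{equation}
with $C'$ independent of $K$. It follows that $\norm{\nabla u}\le C\sqrt u$ and $\norm{\nabla^2u}\le C$ everywhere.

On the head we have $u\le Cr^2$. Indeed, for the smallest current node, either $r\ge T^{2/3}$ and $u\le CT^{4/3}$, or the head is on its floor, where $u\le3T$ and $r\ge T_-^{2/3}\asymp T^{1/2}$. Outside $[0,L]$, use $u\le CL$ and $r\ge L^{2/3}$. Since $\norm{\nabla^i\varphi}\le Cr^{-i}$ for $i=1,2$, the product rule bounds $\nabla^2f$.

\emph{The two ends.} Let $s\le-L$. If $\norm w\le5L$, then $\partial_sf=-1$. Otherwise the radial derivative is at least one. For $s\ge L$, we have $\partial_sf\ge1$ outside the head. It remains to treat $|s|\le L$.

\emph{Points with $\varphi\le1/3$.} We find a derivative $D=\partial_s+V\cdot\nabla_w$, with $\norm V\le C$, that annihilates the last term of \eqref{eq:hard} and satisfies $Du\ge2$ and $D\varphi\le0$. This gives
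\[
 Df=-1+(1-\varphi)Du-uD\varphi\ge1/3 .
\]
If $D\psi_\nu\le0$, then \eqref{eq:height} and the weighted AM--GM inequality give
\[
 D\log u\ge(1-\psi_\nu)\frac2{u_+}+\psi_\nu\frac2{u_\nu}\ge\frac2u .
\]
Outside all shells, $Du=2$. So $V=0$ works during narrowing. It also works outside the head, except where the innermost shell is in phase~5. There we take the velocity of that shell's dilation, which has $D\psi_\nu=0$.

At the remaining points take $V=\gamma'+r'(w-\gamma)/r$, so that $D\varphi=0$. Here $\partial_su\ge2$, and $\nabla_wu=0$ unless the head is climbing. During climbing, $V$ points in the positive $y$-direction. On the head, $\partial_yu\ge0$ where $y\ge a_y$, and the part with $y<a_y$ lies on the floor. Hence $Du\ge2$ again.

\emph{Points with $\varphi>1/3$.} Put $G=u\norm{\nabla_w\varphi}$. By \eqref{eq:cutoff}, $G\ge c(1-\varphi)u/r$. On the head, $|\partial_su|\le Cu/r$ and $|\partial_s\varphi|\le C\norm{\nabla_w\varphi}$. Therefore $|\partial_sf+1|\le CG$.

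We also have $\norm{\nabla_wf}\ge G/2$. During narrowing, all terms of $\nabla_wf$ point radially outward. During climbing, $r=T^{2/3}$, and \eqref{eq:wall} gives $(1-\varphi)\norm{\nabla_wu}\le G/2$ for large $K$. At other times $\norm{\nabla_wf}=G$. Thus $|\partial_sf+1|\le C\norm{\nabla_wf}$, which implies $\norm{\nabla f}\ge c$.
\end{proof}

\section{Proof of the Lower Bound}

We show that a query placed $t$ clock units ahead of the known part of $f$ reveals something new with probability $O(\log L/t)$.

\subsection{Probability of meeting an unrevealed region}

\begin{lemma}[Hidden exit]\label{lem:exit}
Fix $(s,w)$ with $s$ in phases 4--9 of a node $\nu$ of length $T$. Condition on all variables except $\xi_\nu,\zeta_\nu,\tau_\nu$ and the variable $\xi$ of the last child of $\nu$. Then $w$ lies in the head with probability at most $C/T$.
\end{lemma}

\begin{proof}
A fixed convex combination of two independent vectors in $\R^n$, each with density at most $\rho$, has density at most $2^n\rho$. In phases 4--6 the $z$-part of $\gamma$ therefore has density at most $CT_-^{-4}$. The radius is $T_-^{2/3}$, so the probability is at most $CT_-^{-4/3}\le C/T$. The same estimate covers the event $\lambda\le0$ in phase~7.

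If $\lambda>0$, then $\gamma_y-a_y$ is within $2T^{2/3}$ of $\theta-\tau_\nu$. A hit then confines $\tau_\nu$ to an interval of length $CT^{2/3}$ and $\zeta_\nu$ to a ball of radius $T^{2/3}$. This has probability at most $CT^{-1/3}(T^{2/3-5/6})^4=C/T$.

At the end of phase~7 the center has density at most $CT^{-13/3}$. It is independent of $a'_\nu$, whose density is at most $CT^{-5}$. The head has volume $CT^{10/3}$, which gives the claim in phases 8 and~9.
\end{proof}

Fix a leaf $j$ starting at clock $e_j$. Let $\mathcal G_j$ be generated by the variables of all nodes that end by $e_j$. Let $D_j$ consist of the points $(s,w)$ with $s\ge e_j$ that lie in the head or in the shell of a node that is not an ancestor of $j$.

Outside $D_j$, the oracle answer agrees with a $\mathcal G_j$-measurable \emph{shadow answer}. For $s<e_j$ this is the true answer. For $s\ge e_j$ it is computed from \eqref{eq:hard} with $\varphi=0$ and with only the shells of the ancestors of $j$.

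\begin{lemma}[Future-hit bound]\label{lem:hit}
For every $x=(s,w)$,
\[
 \Prob(x\in D_j\mid\mathcal G_j)\le\omega_j(x):=\mathbf 1\{s\ge e_j\}\,\frac{C\log L}{1+\min\{s,L\}-e_j}.
\]
\end{lemma}

\begin{proof}
The claim is trivial if $s<e_j$ or if $s$ lies in the leaf $j$. For $s\ge L$, the root's variable $\xi$ gives probability at most $CL^{10/3-5}$. Otherwise, let $\mu$ be the smallest ancestor of $j$ containing $s$, and let $T$ be its length. If $s$ is in phases 4--9 of $\mu$, apply Lemma~\ref{lem:exit} and $s-e_j\le T$.

In the remaining case, $s$ lies in a child $\nu$ of $\mu$ that comes $i\ge1$ places after the child containing $j$. Thus $s-e_j\le(i+1)T_-$. The point $a_\nu$ involves $i$ steps independent of $\mathcal G_j$. Each coordinate of their sum has a unimodal density bounded by $C/(\sqrt iT_-)$. Folding sums this density over two arithmetic progressions with spacing of order $T^{4/5}$. The conditional density of $a_\nu$ is therefore at most
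\[
 C\bigl(i^{-1/2}T_-^{-1}+T^{-4/5}\bigr)^5\le\frac C{iT_-^5},
\]
where we used $i\le\lceil T^{1/4}\rceil$ and $T^4\asymp T^{1/4}T_-^5$.

Apart from the head in phases 7--9 of $\nu$, the slice of $D_j$ at $s$ lies in a translate by $a_\nu$ of a fixed set of volume $CT_-^4\log L$. This is also true if $\nu$ is a leaf. That set contains $w$ with probability at most $C\log L/(iT_-)$.

In phases 7--9, a hit of the head requires $\norm{w-a_\nu}\le4T_-$, which has probability at most $C/i$. Given this event, Lemma~\ref{lem:exit} bounds the hit probability by $C/T_-$.
\end{proof}

\subsection{The shadow experiment}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a deterministic algorithm with $N$ queries $x_1,\dots,x_N$, and write its output as $x_{N+1}$. The times $e_j$ are $1$-separated, so $\sum_j\omega_j(x)\le C\log^2L$ for every $x$. There are at least $cL/\log^8L$ leaves. If $N+1\le c'L/\log^{10}L$ for a small $c'$, some leaf $j$ therefore satisfies $\E\sum_t\omega_j(x_t)\le1/100$. This sum exceeds $1/10$ with probability at most $1/10$.

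Run the same algorithm on the shadow answers for $j$. Its points are then $\mathcal G_j$-measurable. They agree with the true points up to and including the first one in $D_j$. By Lemma~\ref{lem:admissible}, an output with gradient norm below $c$ lies in $D_j$. So if the true run succeeds with total weight at most $1/10$, then $D_j$ meets the longest initial part of the shadow run that has weight at most $1/10$. By Lemma~\ref{lem:hit}, this has probability at most $1/10$.

The success probability is thus at most $1/5$. Averaging gives the same bound for randomized algorithms, and hence for some fixed instance. Rescaling by constants with $L\asymp M$ proves the theorem for $d=6$, and so for all $d\ge6$.
\end{proof}

\section{The Algorithm in Dimension Five}

\subsection{Overview and local estimates}

The algorithm takes ordinary descent steps only when its shortcuts fail. One shortcut tries to cross a basin by exploring it on a coarse grid. When it fails, it certifies that a sublevel set has large volume near the trajectory. A second shortcut uses such volume, at many scales, to locate a much lower point. We will show that they cannot both fail often.

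Rescale so that $H=1$ and the target is $\norm{\nabla f}\le3$. The gap is then at most $9M$. A \emph{step} uses six function values to estimate the gradient with error at most $1/2$. If the estimate has norm at most $5/2$, the whole algorithm halts and outputs the point. Otherwise the step moves a unit distance against the estimate. Along that segment, $f$ decreases at rate at least $5/2-1/2-1=1$.

Let $k$ be a large absolute multiple of $7000$. Let $b$ be the least integer with $b^{k+1}>9M$, and put $S=b^k$. We may assume that $b$ is large in terms of $k$. We write $X\lessapprox Y$ if $X\le b^CY$ with $C$ \emph{independent of $k$}. This notation absorbs constants and fixed powers of $\log S$. We choose $k$ after all these exponents, so that each such factor $b^C$ is at most $S^{1/10000}$. Define
\[
 \mathcal H=\{S^{i/1000}:829\le i\le1000\},\qquad t(h)=b^2h^{5/7}\quad(h\in\mathcal H).
\]

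An \emph{$h$-cell} is a closed cube of the grid $\sqrt h\,\mathbb Z^5$. Cells are adjacent if they touch. We use two consequences of smoothness.
\begin{enumerate}
\item[(a)] If an $h$-cell contains $y$, then one of its vertices $v$ has $f(v)\le f(y)+5h/8$.
\item[(b)] Every point $v$ is the center of a half-ball of radius $\sqrt h$ on which $f\le f(v)+h/2$.
\end{enumerate}
For (a), average the quadratic upper bound at $y$ over a random vertex with mean $y$. For (b), take the half-ball opposite to $\nabla f(v)$. Choosing one such half-ball at a vertex of each of $n$ distinct cells gives a union of volume at least $cnh^{5/2}$, since the overlap is bounded.

\subsection{Crossing a basin}

For each $h\in\mathcal H$, give every $h$-cell one independent uniform sample point. To \emph{open} a cell is to evaluate $f$ at its sample point, its vertices, and the vertices of its neighbors. These values are stored for the entire run.

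The procedure $\textsc{Cross}(x,h)$ uses $t=t(h)$, $t'=t/b$, an integer point $x_0$ nearest to $x$, and the penalized objective $g(y)=f(y)+\norm{y-x_0}/2$.
\begin{enumerate}
\item Consider the $h$-cells that meet $B(x_0,4t)$ and have a vertex with $f\le g(x)+h$. Explore the component $\Omega$ of a cell containing $x$, opening its cells. If $t'$ previously unopened cells get opened, \emph{abort}.
\item Let $y$ minimize $g$ among $x$ and the sample points of $\Omega$. Take $10t'$ steps from $y$, reaching $y'$. If $\norm{y'-x_0}>3t$, return $y'$.
\item Consider the $t'$-cells that meet $B(x_0,3t)$ and have a vertex with $g\le g(y)-3t'$. Explore the component $\Omega'$ of a cell containing $y'$, and let $z$ be its vertex with least $g$. Take $4t'$ steps from $z$ and return the endpoint.
\end{enumerate}

We will have $\norm{x_0}\lessapprox S$. For fixed $x_0$, $h$, and initial cell, the possible sets $\Omega$ are nested. Hence there are at most $S^{20}$ possible triples $(h,x_0,\Omega)$. The samples miss a fixed set of volume $V$ with probability at most $\exp(-V/h^{5/2})$. Apply this to a subset of $\Omega$ of volume $100h^{5/2}\log S$ on which $g$ is smallest, when $\Omega$ is that large. A union bound shows that, with probability $1-o(1)$, every execution of part~2 satisfies
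\begin{equation}\label{eq:quantile}
 \vol\{p\in\Omega:g(p)<g(y)\}\le100h^{5/2}\log S .
\end{equation}

\begin{lemma}\label{lem:cross}
Under \eqref{eq:quantile}, $\textsc{Cross}(x,h)$ uses $O(t/b)$ new evaluations. Any point it returns is within $5t$ of $x$ and has value at most $f(x)-t$.
\end{lemma}

\begin{proof}
Each step lowers $g$ by at least $1/2$, so $g(y')\le g(y)-5t'$. By (a), a $t'$-cell containing a point $p$ has a vertex with $g\le g(p)+t'$. Thus part~3 is well defined and $g(z)\le g(y)-4t'$.

Call a point of $B(x_0,4t)$ low if its value is at most $g(x)$. By (a), a chain of low points with gaps less than $\sqrt h$ that starts in $\Omega$ stays in $\Omega$. If part~3 is reached, this applies successively to the steps from $y$ to $y'$, to the qualifying vertices of $\Omega'$, and to their half-balls of radius $\sqrt{t'}$. On these half-balls $g<g(y)$. By \eqref{eq:quantile}, the number of cells in $\Omega'$ is at most
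\[
 C(h/t')^{5/2}\log S=Cb^{-7/2}t'\log S\le t' .
\]
This proves the cost bound.

Suppose the path from $z$ stayed in $B(x_0,3t)$. All its cells would then belong to $\Omega'$, and the last one would have a vertex with $g\le g(z)-2t'+t'$. This contradicts the choice of $z$. Hence any returned point is at distance at least $3t-4t'$ from $x_0$ and has $g\le g(x)\le f(x)+1$. Its value is at most $f(x)-t$. The distance bound follows from $t',\sqrt h\ll t$.
\end{proof}

\subsection{The recursion}

List the numbers $1$, $S^{0.83}$, $S^{0.95}$, and $t(h),bh$ for $h\in\mathcal H$ as
\[
 1=T_0<T_1<\dots<T_J=bS .
\]
These are powers of $b$, and $J$ does not depend on $k$. A \emph{call} at scale $T_0$ takes one step, which we call a \emph{basic step}. A call at scale $T=T_j$, $j\ge1$, updates the current point $x$ as follows.
\begin{enumerate}
\item Perform a \emph{search round}. Evaluate $T/b^3$ uniform points of the search ball $B(x,b^{3j}T)$. If $T\in\{S^{0.83},S^{0.95}\}$, also run the probes of Section~\ref{sec:probe}, which query inside this ball. If some point of the round has value at most $f(x)-T/b$, move there and repeat. Return after $b$ successful rounds. If a round fails, call $x$ the \emph{base} of the call and continue.
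\item If $T=t(h)$, run $\textsc{Cross}(x,h)$. Unless it aborts, move to its result and return.
\item Make $T_j/T_{j-1}$ consecutive calls at scale $T_{j-1}$.
\end{enumerate}
The algorithm is a single call at scale $T_J$ from the origin.

The current value never increases, and by induction a completed call lowers it by at least its scale. Since $T_J$ exceeds the gap, the algorithm halts with a correct output before the top call is completed.

Also by induction, the polygonal path of current points during a call has length at most $b^{3j+2}T_j$. The part after the base has length at most $b^{3j-1}T_j$. In particular, the search balls of a call's descendants lie in the search ball of its base. Put $\Lambda=b^{3J}$.

There are at most $S$ search rounds. A union bound shows that, with probability $1-o(1)$, every base $x$ at scale $T$ satisfies
\begin{equation}\label{eq:volume}
 \vol\{p\text{ in the search ball}:f(p)\le f(x)-T/b\}\lessapprox T^4 .
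\end{equation}

\subsection{Probes}\label{sec:probe}

Let $x^*$ be the base of the top call, and put $A^*=\{f\le f(x^*)-S\}$. A probe from $x$ at scale $m$ has stages $i=1,\dots,q$. Stage $i$ has a side length $a_i$, a sublevel set $A_i$, and numbers $v_i,w_i$. The stage \emph{of height $h$} has
\[
 a_i=t(h),\qquad A_i=\{f\le f(x)+2h\},\qquad v_i=h^{5/2}/b^2,\qquad w_i=h^3 ,
\]
except that $A_i=A^*$ when $h=S$. In the last stage we instead use $A_q=\{f\le f(x)-m/b\}$. The two schedules are as follows.
\begin{itemize}
\item For $m=S^{0.83}$, use the heights $S,S^{0.964},S^{0.963},\dots,S^{0.829}$, and replace $w_1$ by $S^{2.88}$.
\item For $m=S^{0.95}$, start with $(a_1,A_1,v_1,w_1)=(S^{0.83},A^*,S^{2.88},S^3)$. Then use the heights $S,S^{0.999},\dots,S^{0.949}$.
\end{itemize}
Set $a_0=m$. A \emph{level-$i$ cube} is a half-open cube of the grid $a_i\mathbb Z^5$; these grids are nested. For a cube $B$, let $2B$ and $B^+$ be its concentric dilates by $2$ and $3\Lambda$.

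A probe is specified by a level-$0$ cube $Q$ meeting $B(x,b^{3j-1}m)$, where $m=T_j$, and by powers of two $bS\ge n_0\ge\dots\ge n_q\ge1$. Initially $Q$ is kept. At stage $i$, select each level-$i$ subcube of a kept level-$(i-1)$ cube independently with probability $n_i/n_{i-1}$. For each selected $B$, evaluate
\[
 \bigl\lceil\vol(B^+)/(n_iv_i)\bigr\rceil
\]
uniform points of $B^+\subset2Q$. Keep $B$ if one of them lies in $A_i$. The probe is stopped after $mS^{-1/2000}$ evaluations.

A search round runs $b$ independent probes for every specification. This costs $\lessapprox mS^{-1/2000}$, and hence at most $m/b^3$.

Let $C_1$ be an absolute constant, fixed in Lemma~\ref{lem:ladder}. A \emph{ladder at $x$} is a specification together with a tree of cubes rooted at $Q$ such that:
\begin{enumerate}
\item[(L1)] each level-$(i-1)$ cube of the tree has at least $n_{i-1}/(2n_i)$ children, for $1\le i\le q$;
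\item[(L2)] $\vol(A_i\cap B^+)\ge n_iv_i$ for each level-$i$ cube $B$ of the tree, for $1\le i\le q$;
\item[(L3)] $n_i\ge b^{-C_1}a_i$ for $0\le i\le q$;
\item[(L4)] $\vol(A_i\cap2Q)\le b^{C_1}n_0w_i$ for $1\le i<q$.
\end{enumerate}

\begin{lemma}\label{lem:probe}
With probability $1-o(1)$, no base has a ladder.
\end{lemma}

\begin{proof}
Condition on the past at the start of a search round, and suppose that there is a ladder at $x$. Consider the corresponding probe without its evaluation limit. By (L1) and (L2), a kept cube of the tree has a kept child in the tree with probability at least $1-\exp(-(1-e^{-1})/2)>1/4$. So the probe finds a point of $A_q$ with probability at least $4^{-q}$.

Any level-$i$ cube $B$ is selected with probability at most $n_i/n_0$. It is then kept with probability at most $2\vol(A_i\cap B^+)/(n_iv_i)$. The cubes $B^+$ have overlap $\lessapprox1$. By (L4), the expected number of kept level-$i$ cubes is $\lessapprox w_i/v_i$ for $1\le i<q$. By (L3), each one has expected cost
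\[
 \lessapprox\frac{a_i^5}{a_{i+1}^5}\cdot\frac{n_{i+1}}{n_i}\cdot\frac{a_{i+1}^5}{n_{i+1}v_{i+1}}
 \lessapprox\frac{a_i^4}{v_{i+1}}
\]
at the next stage. The expected total is therefore
\[
 \lessapprox\frac{m^4}{v_1}+\sum_{i=1}^{q-1}\frac{w_i}{v_i}\,\frac{a_i^4}{v_{i+1}} .
\]
Passing from height $S^\beta$ to height $S^{\beta-0.001}$ contributes $\lessapprox S^{6\beta/7+0.0025}$. The exponents of $S$ are thus bounded as follows.
\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
$m$ & Stage 1 & Stage 2 & Later stages\\
\midrule
$S^{0.83}$ & $3.32-2.5=0.82$ & $0.38+\frac{20}7-2.41<0.828$ & $\frac67(0.964)+0.0025<0.829$\\[2pt]
$S^{0.95}$ & $3.8-2.88=0.92$ & $0.12+3.32-2.5=0.94$ & $\frac67+0.0025<0.86$\\
\bottomrule
\end{tabular}
\end{center}
In both cases the expected cost is $\lessapprox mS^{-1/1000}$. By Markov's inequality, the stopped probe still succeeds with probability at least $4^{-q}/2$. Since $q$ is absolute, all $b$ repetitions fail with probability at most $S^{-2}$. Sum over the search rounds.
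\end{proof}

\section{Proof of the Upper Bound}

Assume \eqref{eq:quantile}, \eqref{eq:volume}, and the conclusion of Lemma~\ref{lem:probe}. There are at most $bS/T$ calls at scale $T$. Each spends $O(T/b)$ evaluations on searching and crossing, for a total of $O(S)$. It remains to count the basic steps.

\subsection{Volume certified by basic steps}

Index the possible basic steps of a call at scale $T$ by $0,\dots,T-1$, including those skipped by shortcuts. An executed basic step is \emph{late} if its index is at least $10T/b$ in every enclosing call of scale $T>1$. At most $10JS$ basic steps are not late. If $x'$ and $x$ are the bases of calls at scales $T'<T$ that enclose a late step, then
\begin{equation}\label{eq:late}
 f(x')\le f(x)-10T/b+T' .
\end{equation}
Indeed, the calls completed between these two bases account for at least $10T/b-T'$ indices.

Every basic step lies in a call at scale $t(h)$ whose crossing aborted. Let $x'$ be the base of that call. Apply (b) at a qualifying vertex of each of the $t(h)/b$ newly opened cells. We call the union of these half-balls the step's \emph{$h$-witness}. It has three properties.
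\begin{enumerate}
\item[(W1)] It lies within $\Lambda t(h)$ of the step, and $f\le f(x')+2h$ on it.
\item[(W2)] The $h$-witnesses of any $n$ basic steps have a union of volume at least $nh^{5/2}/b^2$.
\item[(W3)] If the step is late and $x$ is the base of an enclosing call at scale $T\ge bh$, then $f\le f(x)-T/b$ on the witness.
\end{enumerate}
Property (W1) is immediate. For (W2), the steps belong to at least $n/t(h)$ calls, and different calls open different new cells. This gives at least $n/b$ cells, even if the trajectory revisits the same region. Property (W3) follows from (W1), \eqref{eq:late}, and $t(h)\le h$.

\subsection{Many basic steps produce a ladder}

\begin{lemma}\label{lem:ladder}
For a suitable absolute $C_1$, a run with at least $\sqrt b\,S$ basic steps has a base with a ladder.
\end{lemma}

\begin{proof}
Let $P$ be the set of late steps, each placed at its starting point. Then $S\le|P|\le bS$.

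\emph{Choice of schedule.} Call a grid cube $B$ of side $S^{0.83}$ \emph{rich} if
\[
 \vol(A^*\cap2B)\ge S^{2.88}|P\cap B| .
\]
If at least half of $P$ lies in rich cubes, retain those steps and take $m=S^{0.95}$. Otherwise retain the other steps and take $m=S^{0.83}$.

\emph{Choice of the $n_i$.} For $i=q,q-1,\dots,0$, sort the level-$i$ cubes into dyadic classes by their number of retained steps. Keep only the class containing the most steps. Later rounds remove finer cubes in their entirety. We obtain a set $P'$ with $|P'|\gtrapprox S$, and powers of two $n_0\ge\dots\ge n_q$, such that every occupied level-$i$ cube contains at least $n_i$ and fewer than $2n_i$ steps of $P'$.

The occupied cubes below any occupied root $Q$ satisfy (L1). The trajectory has length $\lessapprox S$, so it meets $\lessapprox S/a_i$ level-$i$ cubes. Hence $n_i\gtrapprox a_i$, which is (L3).

\emph{Verification of (L2).} For an occupied root $Q$, let $x_Q$ be the base of the scale-$m$ call containing the earliest step of $P'\cap Q$. The cube $Q$ is allowed in a probe from $x_Q$. Write $A_i^Q$ for the sets of that probe.

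Every step of $P'\cap Q$ belongs to this call or a later one. For a stage of height $h$, its $h$-witness lies in $A_i^Q$. This follows from (W3) with $T=bS$ when $h=S$, from (W3) with $T=m$ in the last stage, and from (W1) otherwise. Now (W1) and (W2) give (L2). For the special first stage of the second schedule, (L2) follows from richness.

\emph{Choice of a root satisfying (L4).} We claim that, summing over occupied roots,
\begin{equation}\label{eq:sum}
 \sum_Q\vol(A_i^Q\cap2Q)\lessapprox Sw_i\qquad(1\le i<q).
\end{equation}
In the first stage of the first schedule, no root is rich, so the sum is at most $S^{2.88}|P|$. In every other stage with $A_i=A^*$, apply \eqref{eq:volume} to the top call and use the bounded overlap of the cubes $2Q$.

The remaining stages have height $m\le h<S$. Group the roots by the scale-$bh$ call containing the call of $x_Q$. There are at most $S/h$ groups. If $x$ is the base for a group, then \eqref{eq:late} gives $f(x_Q)+2h\le f(x)-h$, and $2Q$ lies in the search ball of $x$. By \eqref{eq:volume}, the group contributes $\lessapprox h^4$. This proves \eqref{eq:sum}.

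There are $\gtrapprox S/n_0$ occupied roots. Divide \eqref{eq:sum} by $w_i$, sum over $i$, and average over the roots. Some root satisfies (L4) for all $i$ at once. None of the exponents in this argument depends on $k$ or $C_1$, so they fix $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemmas~\ref{lem:probe} and~\ref{lem:ladder}, with probability $1-o(1)$ the algorithm halts after fewer than $\sqrt b\,S$ basic steps. Its total number of evaluations is then
\[
 O(\sqrt b\,S)=O\bigl(M^{1-1/(2k+2)}\bigr).
\]
Stopping every run at this budget proves the theorem for $d=5$ and large $M$. Gradient descent handles bounded $M$, and monotonicity handles $d<5$.
\end{proof}

\section{Discussion}

The two proofs meet at the same quantity. In dimension $d$, the analogue of a failed crossing at scale $T$ certifies volume about $T^{d/2+2}$ in a ball of volume $T^d$. For $d=5$, about $\sqrt T$ samples meet this set, which leaves time to search it further. For $d=6$, meeting it already costs $T$ samples. The shells of the hard instance have exactly this volume, up to a logarithm.

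Several questions are not settled here. We have not optimized the exponent in Theorem~\ref{thm:upper}, and the algorithm is not meant for practical use. We do not know whether some logarithmic loss is necessary in dimension six. Finally, noise changes the relative cost of coarse and fine exploration. Our theorems therefore do not identify the critical dimension for the stochastic oracle of~\cite{Zhang}.

\section{Conclusion}

For smooth nonconvex objectives with a global gap, the exponent of gradient descent is optimal in every dimension from six upward, even against randomized algorithms with exact gradients. In every smaller dimension, function values alone give a polynomial improvement.

\end{document}
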